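\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\kk}{\Bbbk}
\newcommand{\fh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\sP}{\mathsf P}
\newcommand{\sL}{\mathsf L}
\newcommand{\sH}{\mathsf H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
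\newcommand{\SO}{\mathrm{SO}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Mel}{Mel}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title{Mixed Hodge polynomials of generic character varieties in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the mixed Hodge numbers of the character varieties attached to a surface of any genus with any number of punctures, an adjoint group of rank two, and generic regular semisimple classes. The main cases are $\SO_5$ and $G_2$. The answer is an explicit two-variable refinement of the counting polynomial of Giannini, Kamgarpour, Nam and Whitbread. It involves a truncation which does not occur in type $A$.
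\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Counting points on a character variety sees the weights in its cohomology, but sees the degrees only through a sign. For $\GL_n$, Hausel, Letellier and Rodriguez-Villegas \cite{HRV,HLRV} carried out the count and conjectured a two-variable refinement giving all mixed Hodge numbers. Schiffmann \cite{Sch} and Mellit \cite{Mel20} determined the Betti numbers, and Mellit \cite{Mel25} proved the curious hard Lefschetz property.

For general reductive groups, points were counted in \cite{BK,KNP,GKNW}. The main result of Giannini, Kamgarpour, Nam and Whitbread \cite[Theorem 2]{GKNW} is that a generic character variety $X$ with regular semisimple monodromy becomes polynomial count after a finite base change, with an explicit counting polynomial $f_X$. Su \cite{Su} has since proved that $X$ is Hodge--Tate and satisfies curious hard Lefschetz and $P=W$. These theorems do not determine the mixed Hodge numbers. Even the formulation of a conjecture for them outside type $A$ is posed as an open problem in \cite[\S1.1]{GKNW}.

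Here we compute these numbers for the adjoint groups of rank two, in every genus and for any number of punctures. This includes $\SO_5$ and $G_2$, the two principal examples of \cite{GKNW}.

\subsection{Generic character varieties}
Let $G$ be a complex adjoint group of rank two, with maximal torus $T$ and Weyl group $W$. Fix $g\geq0$, $n\geq1$ and $S_1,\dots,S_n\in T$, and let $C_i$ be the conjugacy class of $S_i$. Put
\[
X:=\Big\{(a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n)\in G^{2g}\times\prod C_i\ \Big|\ \prod[a_i,b_i]\prod c_i=1\Big\}/\!\!/G.
\]

\begin{ass}\label{a:main}
We have $2g+n\geq3$, and each $S_i$ has centraliser $T$. The tuple is generic: $\prod v_i(S_i)\notin[L,L]$ for all $v_i\in W$ and all proper Levi subgroups $L\supseteq T$.
\end{ass}

These are the hypotheses of \cite{GKNW} for a semisimple group of rank two. The variety $X$ is an orbifold of dimension $d=(2g-2+n)\dim G-2n$. It is Hodge--Tate \cite[Theorem 5.7]{Su}, so its mixed Hodge numbers are the coefficients of
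\[
\HH_X(z,w):=\sum_{i,j}\dim\mathrm{Gr}^W_{2i}H^j(X)\;z^{d-j}w^{2i-j}.
\]
The Poincar\'e polynomial of $X$ is $t^d\,\HH_X(1/t,1)$, and $f_X(q)=q^{d/2}\,\HH_X(\sqrt q,-1/\sqrt q)$.

\begin{thm}\label{t:main}
Under Assumption \ref{a:main}, and with the polynomials $\HH_m$ defined in \S\ref{s:formula}, we have
\[
\HH_X=\begin{cases}
4\,\HH_2& G=\PGL_2\times\PGL_2,\\
3\,\HH_3& G=\PGL_3,\\
2\,\HH_4+2^n\,\HH_2& G=\SO_5,\\
\HH_6+2^n\,\HH_3+3^n\,\HH_2& G=G_2.
\end{cases}
\]
\end{thm}

\subsection{The polynomials $\HH_m$}\label{s:formula}
Write $\{f\}:=f(z,w)+f(w,z)$, and let $u$ be an auxiliary variable. Define
\begin{align*}
t_\pm&:=\pm\frac{(z\pm w)^{2g}}{(z^2\mp1)(w^2\mp1)},\\
R(a,b)&:=\frac{t_+a^n+t_-b^n}{2}-\bigg\{\frac{(z^3+w)^{2g}\big(\frac{a+b}2+\frac{a-b}2z^2\big)^n}{(1-z^4)(z^2-w^2)}\bigg\},\\
M_m(u)&:=\bigg\{\frac{(z^3+w)^{2g}(z^{2m-1}+w)^{2g}\big(1+2u\sum_{i=1}^{m-1}z^{2i}+u^2z^{2m}\big)^n}{(1-z^4)(1-z^{2m})(z^2-w^2)(z^{2m-2}-w^2)}\bigg\}.
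\end{align*}

\subsubsection{The cases $m=2,3$} We put $\HH_2:=R(2,0)^2$ and
\[
\HH_3:=M_3(1)+\frac{(z+w)^{2g}(z^3+w^3)^{2g}(1+2z^2+2w^2+z^2w^2)^n}{(1-z^2)(1-w^2)(w^2-z^4)(z^2-w^4)}+t_+R(6,0)-6^{n-1}t_+^2 .
\]

\subsubsection{The cases $m=4,6$} Let $\gamma$ run over the dihedral group of order $2m$ acting on the plane, and let $s$ be a reflection. Put $p_\gamma:=(1-u)(1-u\det\gamma)$ for $\gamma\neq1$, and $p_1:=(1-u)^2+2mu$. Define rational functions $F_k(z,w)$ and $Z_k(q)$ by
\begin{align}
\sum_kF_ku^k&=M_m(u)+t_+R(p_1,p_s)+t_-R(p_s,p_{-1})
-\frac1{2m}\sum_\gamma\frac{\det\gamma\cdot\det(z+w\gamma)^{2g}\,p_\gamma^n}{\det(z^2-\gamma)\det(w^2-\gamma)},\label{eq:F}\\
\sum_kZ_ku^k&=\sum_\rho c_\rho^{2g-2}\Big((1-u)^2+u\,\frac{q\,d_\rho c_\rho}{(q-1)^2}\Big)^n.\label{eq:Z}
\end{align}
Here $\rho$ runs over the unipotent characters of $\SO_5(\Fq)$, respectively $G_2(\Fq)$, other than the trivial and Steinberg characters. The number $d_\rho$ is the multiplicity of $\rho$ in the permutation character on flags, and $c_\rho:=q^{-\dim G/2}|G(\Fq)|/\rho(1)$. By \cite[\S13]{Car}, these are as follows, with $\Phi_i$ the cyclotomic polynomials in $q$.
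\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|}\hline
q^2c_\rho&d_\rho=2&d_\rho=1&d_\rho=0\\ \hline
m=4&2\Phi_1^2\Phi_4&2\Phi_1^2\Phi_2^2\ (\text{twice})&2\Phi_2^2\Phi_4\\ \hline
m=6&6\Phi_1^2\Phi_6,\ 2\Phi_1^2\Phi_3&3\Phi_1^2\Phi_2^2\ (\text{twice})&6\Phi_2^2\Phi_3,\ 2\Phi_2^2\Phi_6,\ 3\Phi_3\Phi_6\ (\text{twice})\\ \hline
\end{array}
\]
Expanding $F_k(\tau z,\tau w)$ at $\tau=0$ or at $\tau=\infty$ writes $F_k$ as a series of homogeneous terms. Define $\HH_{m,k}$ by the following conditions.
\begin{enumerate}
\item In total degrees less than $8g+2k-8$, it agrees with the expansion of $F_k$ at $0$.
\item In total degrees greater than $8g+2k-8$, it agrees with the expansion of $F_k$ at $\infty$.
\item $\HH_{m,k}(\sqrt q,-1/\sqrt q)=F_k(\sqrt q,-1/\sqrt q)+Z_k(q)$.
\end{enumerate}
The third condition determines the one remaining homogeneous component. Finally,
\[
\boxed{\HH_m:=\sum_{k=0}^{2n}\HH_{m,k}.}
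\]

\begin{rem}
\begin{enumerate}
\item[(i)] The proof shows that each $\HH_{m,k}$ is a polynomial with non-negative coefficients. This is not apparent from the definition.
\item[(ii)] The first two lines of Theorem \ref{t:main} are the values predicted by \cite{HLRV}. We need $\HH_2$ and $\HH_3$ because they return as endoscopic terms for $\SO_5$ and $G_2$.
\item[(iii)] We do not obtain a formula in higher rank. The proof uses that a certain partial resolution has at most one singular point. Its contribution is then undetermined in one degree only, and a point count supplies that degree.
\end{enumerate}
\end{rem}

\subsection{The method}
We express $H^*(X)$ through convolution of character sheaves, and turn these into coherent sheaves on a fourfold $Y$. Several of the ideas come from earlier work. Describing character sheaves by modules over a smash product follows Gunningham \cite{Gun}, Li \cite{Li} and Ho--Li \cite{HL2}. Treating a handle as a coend comes from the character field theory of Ben-Zvi, Gunningham and Nadler \cite{BGN}. Building a projective variety from maps to the full twist is due to Gorsky, Negu\c t and Rasmussen \cite{GNR} and to Elias and Hogancamp \cite{EH}; see \cite{GKO} for such varieties outside type $A$. Varying the eigenvalues at one puncture is a device of Mellit \cite{Mel25}. The steps specific to this paper are the description of $H^*(X)$ as a finite length submodule (Proposition \ref{p:fin}) and the bounds at the singular point of $Y$ (Proposition \ref{p:bounds}).

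\subsection{Structure of the text}
Section \ref{s:prelim} collects what we need about character sheaves, and \S\ref{s:geometry} relates them to $X$. The variety $Y$ is constructed in \S\ref{s:Y} and its singular point is analysed in \S\ref{s:cusp}. We prove Theorem \ref{t:main} in \S\ref{s:proof} and give examples in \S\ref{s:examples}.

\section{Recollections on character sheaves}\label{s:prelim}

\subsection{Conventions}
After spreading out and reducing modulo a large prime, we may assume that $G$ is split over $\Fq$ and $S_i\in T(\Fq)$, and use Frobenius weights in place of Hodge weights. We enlarge $q$ when convenient. We work with the graded $\ell$-adic sheaves of \cite{HL1}, with coefficients $\kk=\overline{\mathbb Q}_\ell$. Thus $\Hom(M,N)$ is the sum of all geometric Ext groups, graded by degree and weight.

\subsubsection{Heights}
A class of degree $j$ and weight $\nu$ is given the \emph{character} $z^{-j}w^{\nu-j}$ and the \emph{height} $\nu/2-j$. The character of a bigraded space is denoted by $\ch$. The shift $[1]$ multiplies characters by $zw$ and raises heights by $1$. The shift $\langle1\rangle:=[1](\frac12)$ multiplies characters by $z$ and raises heights by $\frac12$. All maps are bihomogeneous, and we omit the shifts that make them degree preserving.

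\subsubsection{Convolution}
On sheaves on the adjoint quotient $G/G$ we use the braided product $M*N:=\mathrm{mult}_*(M\boxtimes N)$, with unit $\delta$. The left adjoint of $M*-$ is $M^\dagger*_!-$, where $M^\dagger$ is the Verdier dual of the pull-back of $M$ under inversion. Duality and perversity are normalised on $G$. Fix a Borel subgroup $B=TU$. Let $\Ind$ be parabolic induction from $T$ and $\Res$ its right adjoint. The Springer sheaf $\Spr:=\Ind\delta$ contains $\delta$ as a summand.

The horocycle transform $\HC$, with values in the Hecke category, is monoidal. Its left adjoint $\CH$ satisfies (cf.\ \cite{MV})
\begin{equation}\label{eq:proj}
\CH(F)*M\simeq\CH(F*\HC M).
\end{equation}

\subsection{Series and families}
Let $\kappa$ be a Kummer local system on $T$, viewed also as a point of the dual torus. Its stabiliser $W_\kappa$ is a reflection group because $G$ is adjoint. Let $\Ch$ be the thick category generated by the character sheaves in the series of $\kappa$. It is an ideal for both $*$ and $*_!$. Decompose
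\[
\Ind\kappa\langle2\rangle=\bigoplus_{\phi\in\mathrm{Irr}(W_\kappa)}\phi\otimes A_\phi .
\]
We call a representation \emph{middle} if it is neither $1$ nor $\sgn$, and a character sheaf \emph{middle} if it is neither $A_1$ nor $A_\sgn$. Character sheaves are taken perverse and pure of weight $0$. For our four groups, Lusztig's classification \cite[\S\S16, 23]{Lus} (see also \cite[\S1]{Lus15}) gives the following.

\begin{thm}[Lusztig]\label{t:lus}
\begin{enumerate}
\item[(a)] The character sheaves in the series other than the $A_\phi$ are cuspidal. They occur only when $W_\kappa=W$ has order $8$ or $12$. A cuspidal sheaf $A$ has $\End(A)=\kk$ and is orthogonal to all other character sheaves.
\item[(b)] The series is partitioned into families indexed by the two-sided cells of $W_\kappa$. A member of the family $\mathbf c$ occurs in $\CH(\IC_v)$ for some $v\in\mathbf c$, and occurs in $\CH(\IC_v)$ only if $\mathbf c$ lies in the two-sided ideal generated by $v$. The cells of the longest element and of the identity have families $\{A_1\}$ and $\{A_\sgn\}$.
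\item[(c)] For $\kappa=1$, the middle constituents of the self-dual semisimple complex $\CH(\IC_v)$ lie in perverse degrees $-1,0,1$.
\end{enumerate}
\end{thm}

Let $\cI\subset\Ch$ be generated by $A_1$, and let $\cJ\subset\Ch$ be generated by all character sheaves except $A_\sgn$. By (b) and \eqref{eq:proj}, both are ideals.

\subsection{The category $\cC$}
Let $\Pi$ be the right adjoint of the inclusion of ind-objects of $\Ch$ among all ind-constructible sheaves on $G/G$. As $\Ch$ is an ideal for both products, $\Pi M=M*\one$, where $\one:=\Pi\delta$. We write $\otimes$ for the product of ind-objects of $\Ch$. Its unit is $\one$.

On the torus, the analogue of $\one$ is the union $\tilde\kappa$ of the iterated self-extensions of $\kappa$. Its equivariant endomorphism ring is the ring $\kk[x,y]$ of functions on $\fh\oplus\fh$, where $\fh$ is the reflection representation. The two coordinates $x$ come from $H^2(BT)$ and have character $z^{-2}$. The two coordinates $y$ are logarithms of monodromy and have character $w^{-2}$. All four have height $-1$. Put
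\[
\sP:=\Ind\tilde\kappa,\qquad \cS:=\kk[x,y]\rtimes W_\kappa,
\]
where $W_\kappa$ acts on $\sP$ by the usual action twisted by $\sgn$.

\begin{prop}\label{p:P}
We have $\End(\sP)=\cS$, so that $\sP=\bigoplus\phi\otimes\sP_\phi$. Moreover $\sP_1=\one$, and $\Hom(\sP,A_\phi)=\kk[x]\otimes\phi$ with generators in height $1$. For every $S\in T$, the object $\Pi\Ind\delta_S$ is a sum of $[W:W_\kappa]$ copies of $\sP$.
\end{prop}

\begin{proof}
The Mackey filtration of $\Res\sP$ shows that $\End(\sP)$ and $\cS$ have the same character, all terms being even. The algebra $\cS$ acts faithfully on the equivariant stalk at a regular semisimple element. This proves the first claim. Next, $\Pi\Ind\delta_S$ is the sum of the $\Ind\tilde\kappa'\simeq\sP$ over $\kappa'\in W\kappa$. The sheaf $\delta$ is the sign part of $\Spr$ for the usual action, which gives $\sP_1=\one$. The last formula follows from the Koszul coresolution of $\kappa$ by $\tilde\kappa$, whose factor $\Lambda^2\fh$ cancels our twist.
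\end{proof}

Let $\cC$ be the thick category generated by $\sP$ and the cuspidal sheaves. It contains $\Ch$. Since $\cS$ has finite global dimension, an ind-object $N$ lies in $\cC$ as soon as $\Hom(\sP,N)$ is finitely generated and its cuspidal multiplicities are finite. A projective resolution of $\Hom(\sP,N)$ then gives a filtration of the non-cuspidal part of $N$ by objects $\sP_\phi$. For constructible $M$, the module $\Hom(\sP,M)$ is a Mellin transform of $\Res M$, hence finitely generated \cite{GL}. Thus $\Pi M\in\cC$, and $\cC$ is closed under $\otimes$. We say that $N\in\cC$ has \emph{finite length} if $\Hom(\sP,N)$ does. Such objects lie in $\Ch$.

\begin{prop}\label{p:dual}
The category $\cC$ is rigid and $\sL:=\sP_\sgn$ is invertible. We have $\sP^\vee\otimes\sL\simeq\sP$, and $N^\dagger\simeq N^\vee\otimes\sL[2]$ for $N\in\Ch$. On $\Ch$ we have $\Hom(\delta,-)=\Hom(\sL[2],-)$.
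\end{prop}

\begin{proof}
Let $M$ be constructible and let $\lambda=M^\dagger*_!-$ be the left adjoint of $\Pi M\otimes-$. After forgetting equivariance, $\HC(\Pi M)$ lies in the thick category generated by the standard objects of the free monodromic Hecke category. These are invertible \cite{BY,Ete}, so it is dualisable. By \eqref{eq:proj}, $\lambda\CH(F)=\CH(\HC(\Pi M)^\vee*F)$. Hence $\lambda(N\otimes N')\to\lambda(N)\otimes N'$ is an isomorphism for $N=\CH(F)$. Now $\one$ is a summand of $\Pi\Spr$, which is $\CH$ of the unit. So $\lambda=\lambda(\one)\otimes-$, and $\Pi M$ is dualisable. This proves rigidity.

On local systems on $T$ in the series of $\kappa$, we have $\Hom(\delta,-)=\Hom(\tilde\kappa[2],-)$. Thus $\Hom(\Spr,-)=\Hom(\Pi\Spr[2],-)$ on $\Ch$, and the summand $\Hom(\delta,-)$ equals $\Hom(\sL'[2],-)$ for a summand $\sL'$ of $\Pi\Spr$. The identity $\Hom(M,N)=\Hom(\delta,M^\dagger*N)$ now gives both duality formulas, with $\sL'$ in place of $\sL$. As $\dagger$ is an anti-equivalence of $\Ch$, the object $\sL'$ is invertible. So $\sL'=\sP_\epsilon$ for a linear character $\epsilon$. The lowest degree class of $\Hom(\sP_\epsilon,\Ind\kappa)$ belongs to $A_\epsilon$. That of $\Hom(\delta,\Ind\kappa)$ is the fundamental class of $G/B$, which belongs to $A_\sgn$. Hence $\epsilon=\sgn$.
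\end{proof}

We shall use the following consequence of rigidity. If $\Hom(K,-)$ vanishes on an ideal, then $K^\vee$ annihilates that ideal. So does $K$, being a summand of $K\otimes K^\vee\otimes K$.

\subsection{The handle}\label{s:handle}
Let $\mathcal E$ be the ind-object on $G/G\times G/G$ with $\Hom(N\boxtimes N',\mathcal E)=\Hom(N\otimes N',\one)$ for $N,N'\in\cC$. Convolving its two variables gives the coend
\begin{equation}\label{eq:coend}
\int^{N}N\otimes N^\vee=\sH_0\oplus\bigoplus_{A\ \text{cuspidal}}A\otimes A^\vee .
\end{equation}
Since $\Hom(\sP\boxtimes\sP^\vee,\mathcal E)$ is the diagonal bimodule $\cS$, the object $\sH_0$ has a filtration with quotients $(\Lambda^i(\fh\oplus\fh)\otimes\sP\otimes\sP^\vee)^{W_\kappa}[i]$. Its connecting maps are those of the Koszul complex computing Hochschild homology of $\cS$. Let $\sH$ be the product of \eqref{eq:coend} with $\sL[2]$.

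Let $\iota:G/G\to G/G\times G/G$ send $a$ to $(a,a^{-1})$. Convolving the two variables of $\iota_*\omega$ gives the direct image $\mathrm{comm}_*\omega$ of the dualising sheaf under the commutator map. Up to a fixed shift,
\[
\Hom(N\boxtimes N',\iota_*\omega)=\Hom(N,N'^\dagger)=\Hom(N\otimes N',\sL[2])\qquad(N,N'\in\Ch).
\]
Therefore $\Pi(\mathrm{comm}_*\omega)$ is a shift of $\sH$.

\section{Generic character varieties}\label{s:geometry}
In this section we let the eigenvalues at the last puncture vary. Put
\[
\cR:=\Big\{(a_1,\dots,b_g,c_1,\dots,c_{n-1})\in G^{2g}\times\prod_{i<n}C_i\ \Big|\ \prod[a_i,b_i]\prod c_i\in B\Big\},
\]
and let $e:\cR\to T$ be the torus part of the product. For a $T$-variety $Z$ with an invariant map to $T$, let $\Mel_\kappa(Z)$ be its equivariant Borel--Moore homology with coefficients in the dual of $\tilde\kappa$. This is a finitely generated $\kk[x,y]$-module, normalised so that a point gives $\kk[x,y]$. The dualising sheaf of $C_i$ is a shift of $\Ind\delta_{S_i}$. So \S\ref{s:prelim} gives, up to a shift,
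\begin{equation}\label{eq:mel}
\Mel_\kappa(\cR)\simeq\Hom\big(\one,\sH^{\otimes g}\otimes\sP^{\otimes n}\otimes\sL^{-1}\big)^{\oplus[W:W_\kappa]^{n-1}}.
\end{equation}
In particular, its character depends only on the $W$-orbit of $\kappa$.

\subsection{Two lemmas on Mellin transforms}

\begin{lem}\label{l:GL}
Let $K$ be a bounded constructible complex on a torus over $\Fq$, whose Mellin transform vanishes at all but finitely many Kummer characters. Then $K$ is an iterated extension of shifted Kummer local systems.
\end{lem}

\begin{proof}
The Mellin transform is $t$-exact, and its generic rank is the Euler characteristic \cite[\S3.4]{GL}. So the hypothesis passes to the simple perverse constituents of $K$, and these have Euler characteristic zero. Such a sheaf is a twist of a pull-back from a quotient torus \cite[Theorem 5.1.1]{GL}. The twisting character can be taken of finite order, because Frobenius permutes the constituents. Now use induction on the dimension.
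\end{proof}

\begin{lem}\label{l:cut}
Let $Z\subset\cR$ be obtained by prescribing the Bruhat cell of every $a_i,b_i,c_i$. If one of the cells is $BvB$ with $v\notin W_\kappa$, then $\Mel_\kappa(Z)=0$.
\end{lem}

\begin{proof}
Replace the last puncture by a boundary circle. The stack $\cR/B$ classifies local systems with a flat $B$-reduction along this circle. The generators are represented by disjoint arcs with both ends on the circle, and the Bruhat cell of a generator is the relative position of the reductions at its two ends. Cut the surface along the arc in question. The regluings which match the reductions form a torsor under $B\cap vBv^{-1}$. They preserve all the Bruhat cells, and $t\in T$ multiplies $e$ by $(t^{-1}v^{-1}(t))^{\pm1}$. Hence $e^*\kappa$ is a non-trivial Kummer sheaf on every fibre of the cutting map, and the homology vanishes.
\end{proof}

The same proof applies with $G$ replaced by a Levi subgroup $L\supseteq T$ and $C_i$ by $C_i\cap L$. We write $\cR_L$ for the resulting variety.

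\subsection{A stratification}
Let $r$ be the number of positive roots. Choose a general point $\xi$ in the chamber $B$ of the spherical building of $G$. This building is a metric graph of girth $2\pi$, and the fixed set of a tuple in $\cR$ is convex. If the fixed set comes within distance less than $\pi/2$ of $\xi$, it therefore has a unique nearest point. Let $\cR^s$ be the open set where this does not happen.

The nearest point is either $\xi$ or a $B$-translate of one of $r$ vertices $Q_1,\dots,Q_r$ of the standard apartment. The Levi subgroups $L_i$ of these parabolic subgroups run over all Levi subgroups of semisimple rank one containing $T$. We obtain strata $\cR_0,\cR_1,\dots,\cR_r$ of $\cR\setminus\cR^s$. Ordered by distance from $\xi$, they have closed initial unions, because the vertices of one type within a given distance form a Schubert variety.

A tuple fixed by a non-trivial subtorus lies in some $L_i$. Hence $T$ acts on $\cR^s$ with finite stabilisers, and a power of the ideal $(x)$ kills $\Mel_\kappa(\cR^s)$.

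\subsubsection{The closed stratum}
The stratum $\cR_0$ consists of the tuples in $B$. It is an affine bundle of rank $r(2g+n-1)$ over $T^{2g}\times W^{n-1}$, and $e$ is locally constant on it. So $\Mel_\kappa(\cR_0)$ is free, with generators of character
\begin{equation}\label{eq:free}
|W|^{n-1}z^a(z+w)^{4g},\qquad a:=2r(2g+n-1)+4g.
\end{equation}

\subsubsection{The other strata}
Fix $i\geq1$ and write $Q=Q_i$, $L=L_i$. Let $\cR^s_L\subset\cR_L$ consist of the tuples not contained in $B\cap L$. Let $Z\subset\cR$ consist of the tuples in $Q$ whose image in $L$ lies in $\cR_L^s$. The map $B\times^{B\cap Q}Z\to\cR_i$ is proper and bijective.

We claim that $Z\to\cR_L^s$ is an iterated affine bundle. On each graded piece $\mathfrak v$ of the unipotent radical of $Q$, the condition that the product lie in $B$ is an affine equation with values in $\mathfrak v/(\mathfrak v\cap\mathfrak b)$. Its linear part is surjective unless the tuple fixes a non-zero vector in the sum of the positive root spaces of $\mathfrak v^*$. Let $\alpha$ be the positive root of $L$. Then $\xi$ is a positive combination of $\check\alpha$ and of the cocharacter defining $Q$. So every positive root of $\mathfrak v^*$ pairs positively with $\check\alpha$. In a representation of $\SL_2$, a non-zero vector having only positive weights has its stabiliser in the Borel subgroup. This is excluded on $\cR_L^s$, and the claim follows.

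The number of equations equals $\dim B/(B\cap Q)$. Hence
\begin{equation}\label{eq:plane}
\Mel_\kappa(\cR_i)=\Mel_\kappa(\cR^s_L)\langle2(r-1)(2g+n-1)\rangle.
\end{equation}
Let $s$ be the reflection of $L$. By Lemma \ref{l:cut}, this module vanishes unless $s\in W_\kappa$. On $\cR_L^s$ the centre $Z(L)$ acts trivially, $T/Z(L)$ acts with finite stabilisers, and $e$ takes values in finitely many cosets of $\check\alpha(\mathbb G_m)$. Applying Lemma \ref{l:GL} to these cosets shows that \eqref{eq:plane} is a Cohen--Macaulay module supported on the plane $\fh^s\oplus\fh^s$, and free of finite rank over the coordinates of that plane.

\subsection{The cohomology of $X$}
We write $E^\fin$ for the largest submodule of finite length of a module $E$.

\begin{prop}\label{p:fin}
For every $\kappa$ we have $\Mel_\kappa(\cR)=E'\oplus\Mel_\kappa(\cR)^\fin$. Here $E'$ contains the free module $\Mel_\kappa(\cR_0)$, and the quotient is zero or Cohen--Macaulay of dimension two. Moreover,
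\[
\HH_X=z^{-a}(zw)^{-2}\sum_\kappa\ch\Mel_\kappa(\cR)^\fin,
\]
where the sum is over those $\kappa$ for which $W_\kappa$ has rank two.
\end{prop}

\begin{proof}
Put $E':=\Mel_\kappa(\cR\setminus\cR^s)$. The connecting maps between the strata vanish, since the modules involved have distinct associated primes and only the closed stratum gives a torsion-free one. So $E'$ has the stated form. It has no element killed by a power of $(x)$, which gives an exact sequence
\[
0\to E'\to\Mel_\kappa(\cR)\to\Mel_\kappa(\cR^s)\to0.
\]

Suppose that $W_\kappa$ lies in the Weyl group of a proper parabolic subgroup $Q\supseteq B$. The complement of the tuples in $Q$ contributes nothing, by Lemma \ref{l:cut}. Thus $\Mel_\kappa(\cR^s)=0$. By \eqref{eq:mel}, \eqref{eq:free} and \eqref{eq:plane}, the characters of $E'$ and $\Mel_\kappa(\cR)$ depend only on the orbit of $\kappa$. So $\Mel_\kappa(\cR^s)=0$ whenever $W_\kappa$ has rank less than two.

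By Lemma \ref{l:GL}, the direct image of $\omega$ under $\cR^s/T\to T$ is an extension of Kummer sheaves. Hence the modules $\Mel_\kappa(\cR^s)$ have finite length. Their sum is the equivariant Borel--Moore homology of any fibre, shifted by $[2]$. The fibre over $S_n^{-1}$ is the product of $U$ with a $T$-torsor over the orbifold $X$. Its homology has character $z^{2r+4+d}\,\HH_X=z^a\,\HH_X$. Finally, the exact sequence splits because $E'$ has depth at least two.
\end{proof}

\section{A partial resolution}\label{s:Y}
Until the end of \S\ref{s:count}, we fix $\kappa$ with $W_\kappa$ dihedral of order $2m$, where $m\in\{2,3,4,6\}$, and write $W$ for $W_\kappa$. Let $f_x$ and $f_y$ be the anti-invariants of degree $m$ in $x$ and in $y$, and put $\Delta:=x\wedge y$. These are maps $\sL\to\one$. We write $N(k):=N\otimes\sL^{-k}$. Let $K_0$ be the product of the cones of the four basic invariants in $x$ and in $y$. It has finite length.

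\subsection{Three fixed points}
Realising Koszul resolutions gives objects $\bar A_\phi\in\cC$ with $\Hom(\sP,\bar A_\phi)=\kk[y]\otimes\phi$. The space $\Hom(\bar A_\phi,A_\psi)$ is a line, in a fixed bidegree, if $\psi=\phi\otimes\sgn$, and is zero otherwise. So $\Hom(\bar A_\phi,-)$ counts the perverse constituents $A_{\phi\otimes\sgn}$. In particular, $\cJ$ is the kernel of $\Hom(\bar A_1,-)$ on $\Ch$.

Let $\cT$ be the ideal of objects of $\cJ$ which have finite length and annihilate $\cI$. It contains the cuspidal sheaves.

\begin{lem}\label{l:T}
The cones of $\Delta:\sL\to\one$ and $(x,y):\sP_\fh\to\one^{\oplus2}$ annihilate $\cT$.
\end{lem}

\begin{proof}
Let $N\in\cT$ and $E_\phi:=\Hom(\sP_\phi,N)$. Multiplication by $ax+by$ gives a complex
\[
E_1\otimes\cO(-1)\to E_\fh\otimes\cO\to E_\sgn\otimes\cO(1)
\]
on $\PP^1$, equivariant for the torus of the bigrading. Its fibres at the two fixed points are the first pages of spectral sequences converging to $\Hom(\bar A_1,N)=0$ and $\Hom(A_1,N)=0$. So its middle cohomology vanishes at these points, hence in every fibre. The outer cohomology sheaves are then vector bundles. At both fixed points, $d_2$ identifies their fibres with the same shift, so they have the same rank and degree. The first has negative degree and the second has positive degree, unless they vanish. Hence the complex is exact.

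Twisting by $\cO(-1)$ and $\cO(-2)$ and taking cohomology shows that $\Delta:E_1\to E_\sgn$ and $(x,y):E_1^{\oplus2}\to E_\fh$ are bijective. Thus $\Hom(\cone,-)$ vanishes on $\cT$ for both cones.
\end{proof}

Put
\[
K_x:=K_0\otimes\cone\Delta\otimes\cone f_y,\quad K_y:=K_0\otimes\cone\Delta\otimes\cone f_x,\quad K_o:=K_0\otimes\cone f_x\otimes\cone f_y.
\]
The harmonic polynomials in $x$ and in $y$ define maps $\theta_x,\theta_y:\sP\to\one^{\oplus2m}$. These contain $f_x$ and $f_y$ as direct summands.

\begin{lem}\label{l:three}
We have $K_o\in\cT$, and the objects $K_x\otimes\cone\theta_x$, $K_y\otimes\cone\theta_y$ and $\cone f_x\otimes\cone\Delta\otimes\cone f_y$ vanish.
\end{lem}

\begin{proof}
Since $\kk[x]$ is free over $\kk[x]^W$ on the harmonic polynomials, $\Hom(\cone\theta_x,A_1)=0$. So $\cone\theta_x$ annihilates $\cI$. Next, $\Hom(\bar A_1,\theta_y)$ is the map $\kk[y]\to(\kk[y]^{\sgn})^{\oplus2m}$ which antisymmetrises the products with the harmonic polynomials. It is bijective, so $K_0\otimes\cone\theta_y\in\cJ$. Therefore $K_0\otimes\cone\theta_x\otimes\cone\theta_y$ lies in $\cT$, and it is annihilated by $\cone\Delta$. Pass to summands. For the last assertion, remove $K_0$ by Nakayama's lemma.
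\end{proof}

\subsection{Coherent sheaves}
Let $\mathfrak c:=(\fh\oplus\fh)/W$, and give $\PP^2$ the coordinates $f_x,\Delta,f_y$. The self-braiding of $\sL$ is a scalar fixing the non-zero map $\Delta\otimes\Delta$, so it is $1$. Hence, for $N\in\cC$, the graded module $\bigoplus_{k\geq0}\Hom(\one,N(k))$ defines a bigraded sheaf $\cH(N)$ on $\PP^2\times\mathfrak c$. This sheaf is coherent. Indeed, the module of $N$ is finitely generated if that of $N\otimes\cone f$ is, and after three such steps we reach zero.

The torus of the bigrading has three fixed points $p_x,o,p_y$ on $\PP^2\times\mathfrak c$. They are cut out by $K_x,K_o,K_y$. Inverting bihomogeneous elements gives, in the usual way \cite{BF}, localisations of $\cC$ to invariant open sets $V$, groups $H^*(V,N)$, and groups with supports. There are \v Cech spectral sequences
\begin{equation}\label{eq:ss}
H^i(V,\cH(N))[-i]\Longrightarrow H^*(V,N),
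\end{equation}
and likewise with supports. By Lemma \ref{l:three}, the cohomology of the whole space is $\Hom(\one,N)$. If $N\otimes K_x=0$, then Nakayama's lemma for $\cH(N^\vee\otimes N)$ shows that $N$ vanishes near $p_x$. The same holds at $o$ and $p_y$.

\subsubsection{The variety $Y$}
Let $Y^\circ\to\mathfrak c\setminus0$ be the minimal resolution of the transversal $A_1$ singularities. The anti-invariants $f_x,\Delta,f_y$ generate a line bundle $\cO(1)$ on $Y^\circ$, and embed $Y^\circ$ in $\PP^2\times(\mathfrak c\setminus0)$. Let $\pi:Y\to\mathfrak c$ be the normalisation of the closure. The fibre $\pi^{-1}(0)$ has dimension at most two. Write $Y_x,Y_o,Y_y$ for the affine open sets where $f_x,\Delta,f_y$ do not vanish.

\begin{lem}\label{l:O}
The variety $Y$ is Cohen--Macaulay, and $\cH(\one)=\cO_Y$.
\end{lem}

\begin{proof}
For $k=-1,0,1$, the module $\Gamma_k:=\Hom(\one,\one(k))$ consists of the invariants or anti-invariants in $\kk[x,y]$. It is maximal Cohen--Macaulay, and equals $R\pi_*\cO(k)$ over $\mathfrak c\setminus0$. Consider Beilinson's complex on $\PP^2\times\mathfrak c$,
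\[
\Gamma_{-1}\otimes\Omega^2_{\PP^2}(2)\to\Gamma_0\otimes\Omega^1_{\PP^2}(1)\to\Gamma_1\otimes\cO .
\]
Away from $\PP^2\times0$ it resolves $\cO_{Y^\circ}(1)$. Its terms have depth six, so by the acyclicity lemma it resolves a Cohen--Macaulay sheaf of dimension four. That sheaf must be $\cO_Y(1)$. It follows that $H^{>0}(Y,\cO(k))=0$ for $k\geq-1$, and that $H^0(Y,\cO(k))=\Gamma_k$ for $|k|\leq1$.

By Lemma \ref{l:three}, $\one(k)$ is the total object of the Koszul complex $\one(k-3)\to\one(k-2)^{\oplus3}\to\one(k-1)^{\oplus3}$. The same complex resolves $\cO_Y(k)$. Induction gives $\Hom(\one,\one(k))=H^0(Y,\cO(k))$ for all $k\geq2$.
\end{proof}

\subsubsection{Charts}\label{s:charts}
Let $a_2,a_m$ be the basic invariants of $x$, and write $y=\eta_2\nabla a_2+\eta_m\nabla a_m$. Up to scalars, $\Delta/f_x=\eta_m$, and $f_y/f_x\equiv\eta_2^m$ modulo $\eta_m$. So $\kk[a_2,a_m,\eta_2,\eta_m]$ is finite and birational over $\kk[\mathfrak c][\Delta/f_x,f_y/f_x]$. Thus $Y_x\simeq\mathbb A^4$, with coordinates of characters
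\[
z^{-4},\quad z^{-2m},\quad z^2w^{-2},\quad z^{2m-2}w^{-2}.
\]
The chart $Y_y$ is obtained by exchanging $z$ and $w$. For $m\geq3$, the ring $\kk[Y_o]$ is generated in heights $\leq-1$, so $Y_o$ is a cone with vertex $o$.

For $m=2$ we have $Y=T^*\PP^1\times T^*\PP^1$. For $m=3$, $Y$ is the Hilbert scheme of three points in the plane with sum zero, since the three sections generate its ample line bundle. Put $Y':=Y$ if $m\leq3$, and $Y':=Y\setminus o=Y^\circ\cup Y_x\cup Y_y$ if $m\geq4$. In all cases $Y'$ is smooth.

Let $\cP_\phi$ be the vector bundle on $Y^\circ$ obtained by pulling back $(\kk[x,y]\otimes\phi)^W$ and dividing by torsion.

\begin{prop}\label{p:free}
On $Y'$ the objects $\sP_\phi$ and $\sH$ are locally sums of shifts of $\one$. The bundle $\cH(\sP_\phi)$ extends $\cP_\phi^\vee$, and its fibre at $p_x$ has character the fake degree of $\phi$ evaluated at $z^2$. Moreover,
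\[
\cH(\sH)|_{Y'}\simeq\cO(-1)[2]\otimes\bigoplus_i\Omega^i_{Y'}[i].
\]
\end{prop}

\begin{proof}
By Lemma \ref{l:three}, $\theta_x$ and $\theta_y$ trivialise $\sP$ near $p_x$ and $p_y$. They then do so on $Y_x$ and $Y_y$, which the torus contracts to these points. The idempotents of $1$ and $\sgn$ generate an ideal of finite codimension in $\cS$. So, locally on $\mathfrak c\setminus0$, the object $\sP$ is a summand of a sum of copies of $\one$ and $\sL$. This treats $Y^\circ$ and identifies the bundle. If $m\leq3$, then $\sP$ is a sum of copies of $\one$, $\sP_\fh$ and $\sL$, and Lemma \ref{l:T} trivialises it near $o$. It is then locally free everywhere, because a non-empty closed invariant set contains a fixed point.

Cuspidal sheaves lie in $\cT$, so they are supported at $o$. Let $V\subset Y'$ be an invariant affine open set on which $\sP$ is trivial. The localised category consists of modules over the $E_2$-algebra $\Lambda=\End_V(\one)$, and the coend \eqref{eq:coend} becomes the algebra $\Lambda\otimes_{\Lambda\otimes\Lambda}\Lambda$. As $H^*(\Lambda)=\kk[V]$ is even and smooth, the multiplicative Tor spectral sequence starts from $\bigoplus\Omega_V^i[i]$. It is generated in filtration at most one, so it degenerates. The odd part of filtration one is $\Omega^1_V[1]$, and antisymmetrised products of it split the filtration canonically.
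\end{proof}

\section{The singular point}\label{s:cusp}
Let $m=4$ or $6$. Then $\kappa$ is central, and after tensoring with a multiplicative local system on $G$ we may assume $\kappa=1$.

Put $\ell(1)=0$, $\ell(\sgn)=2$, and $\ell(\phi)=1$ for middle $\phi$. A \emph{monomial} is a tensor product of objects $\sP_\phi$, $\sH$ and their duals. Its \emph{level} is additive, changes sign under duality, and equals $\ell(\phi)$ for $\sP_\phi$ and $4$ for $\sH$.

\begin{prop}\label{p:bounds}
Let $N$ be a monomial of level $\ell$. Then:
\begin{enumerate}
\item[(a)] $H^*(Y_o,N)$ has heights $\leq\ell$.
\item[(b)] The cohomology $H^*_o(N)$ with support at $o$ has heights $\geq\ell$.
\item[(c)] $H^0(Y_o\setminus o,\cH(N))$ has heights $\leq\ell$.
\item[(d)] $H^3(Y',\cH(N))$ has heights $\geq\ell+4$.
\end{enumerate}
\end{prop}

We write $\Hom_o$ for morphisms after localising to $Y_o$, that is, after inverting $\Delta$. Since $K_o\in\cT$ and $Y_o$ is a cone, both maps of Lemma \ref{l:T} are isomorphisms on $Y_o$. In particular, $\sL\simeq\one[2]$ there.

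\subsection{A monoidal test}

\begin{lem}\label{l:quot}
If $A$ is a middle character sheaf, then $\Hom_o(A,N)=\Hom_{\cC/\cI}(A,N)$.
\end{lem}

\begin{proof}
Let $A'$ be cuspidal, or one of the $\bar A_\phi$ with $\phi\neq\sgn$. Then $\Hom(A',-)$ vanishes on $\cI$, and $A'^\vee\otimes A$ has finite length. So $A'^\vee\otimes A\in\cT$, and $\Hom(A',A\otimes\cone\Delta)=0$ by Lemma \ref{l:T}. Hence $A\otimes\cone\Delta\in\cI$.

On the other hand, $f_x$ identifies $\sL\otimes A_1$ with $A_1\langle2m\rangle$. Thus $\Delta$ acts on $A_1$ by an endomorphism of degree $2-2m<0$, which is zero. The tower of the $A\otimes\sL^k$ therefore has cones in $\cI$ and is orthogonal to $\cI$ in the limit. So it computes morphisms in the quotient.
\end{proof}

Let $Q\supset B$ be one of the two maximal parabolic subgroups. It has orbits of dimensions $0,2,\dots,m-2$ and $m-1$ on $G/Q$. Their closures are rationally smooth, so the simple objects $\IC_i$ on $Q\backslash G/Q$ are constant sheaves shifted by $\langle i\rangle$. Let $\mathcal D_Q$ be the quotient of this Hecke category by the ideal generated by $\IC_{m-1}$. It is monoidal with unit $\IC_0$. By the multiplication table of a dihedral Hecke algebra, in $\mathcal D_Q$ each product $\IC_i*\IC_j$ is a sum of \emph{unshifted} simple objects.

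\begin{lem}\label{l:hecke}
The morphisms between the simple objects of $\mathcal D_Q$ are spanned by the identities and by classes of height $\leq-1$.
\end{lem}

\begin{proof}
Put $C:=\IC_{m-1}$. The morphisms from $\IC_i$ to $\IC_j$ in $\mathcal D_Q$ are computed by the cone of
\begin{equation}\label{eq:bar}
\Hom(C,\IC_j)\otimes^{\mathbb L}_{\End(C)}\Hom(\IC_i,C)\to\Hom(\IC_i,\IC_j).
\end{equation}
The target is pure and even, so it satisfies the assertion. So does $\End(C)=H_Q^*(G/Q)$. The two modules on the left are the equivariant cohomology rings of the orbit closures. They are cyclic, with generators in heights $-(m-1-j)/2$ and $-(m-1-i)/2$. By the bar resolution, the source contributes to the cone in heights $\leq-1$, unless $i=j=m-2$. In that case the relations of the modules lie at least $m-1\geq3$ below their generators. So the only possible contribution of height $0$ is the product of the generators. It cancels, since it maps to the non-zero class of an ample divisor.
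\end{proof}

The functor $\Psi_Q(N):=N*\IC_0$ from $\cC$ to $\mathcal D_Q$ is monoidal. Before passing to the quotient, it has a left adjoint $\CH_Q$, and these two functors send $\cI$ and the ideal of $C$ into each other. Applying $\CH$ to the pull-back of $\IC_i$ to $B\backslash G/B$ gives $\CH_Q(\IC_i)\otimes H^*(\PP^1)$, up to a shift. Theorem \ref{t:lus}(b),(c) then shows that $\CH_Q(\IC_i)\langle4\rangle$ is the sum of an object of $\cI$ and of unshifted middle character sheaves. (The shift $4$ is the dimension of the Levi subgroup.) For $i=0$ we get the induction of the constant sheaf from $Q$, so every middle $A_\phi$ occurs for one of the two choices of $Q$. By adjunction and Lemma \ref{l:quot},
\begin{equation}\label{eq:adj}
\Hom_{\mathcal D_Q}(\IC_i,\Psi_QN)=\bigoplus_A\Hom_o(A,N)\langle4\rangle,
\end{equation}
where $A$ runs over these middle summands.

We write $N\preceq h$ if, for both $Q$, the object $\Psi_Q(N)$ is a summand of an iterated extension of simple objects shifted by heights $\leq h$.

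\begin{lem}\label{l:test}
\begin{enumerate}
\item[(i)] $\one\preceq0$. If $N\preceq h$ and $N'\preceq h'$, then $N\otimes N'\preceq h+h'$.
\item[(ii)] $N\preceq h$ if and only if $\Hom_o(A,N)$ has heights $\leq h-2$ for all $A$ occurring in \eqref{eq:adj}.
\item[(iii)] If $N\preceq h$, then $H^*(Y_o,N)$ has heights $\leq h$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because products of simple objects are unshifted.

One direction of (ii) follows from Lemma \ref{l:hecke} and \eqref{eq:adj}. Conversely, suppose that $\bigoplus_i\Hom(\IC_i,F)$ has heights $\leq h$. Map a sum of shifted simple objects to $F$ by minimal generators of this module. The kernel on morphism spaces has heights $\leq h-1$, so the cone again satisfies the hypothesis. Iterating writes $F$ as a colimit of extensions of the required kind. Being compact, $F$ is a summand of a finite one.

For (iii), put $E:=\Hom_o(\sP,N)$. It is bounded above in height, by coherence. Let $h'$ be minimal such that each isotypic part $E_\phi$ has heights $\leq h'-\ell(\phi)$. Recall that $E_\fh=xE_1\oplus yE_1$ and $E_\sgn=\Delta E_1$. In height $h'-1$, the submodule $(y)E$ is just $yE_1$. So $E/(y)E$ has a non-zero class of middle type in that height. Now $\Hom_o(\Ind\kappa,N)$ is computed by a spectral sequence starting from the Koszul complex of $y$ on $E$. Our class survives, since differentials lower height by one and the only possible source of $d_2$, the part of $E$ in height $h'$, has trivial type. Thus $\Hom_o(A_\phi,N)$ is non-zero in height $h'-2$ for some middle $\phi$. By (ii), $h'\leq h$.
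\end{proof}

\subsection{Proof of (a)}
By Lemma \ref{l:test}, it suffices to show that $N\preceq\ell$ when $N$ is a single factor. For $\one$ and $\sL^{\pm1}$ this is clear.

\subsubsection{Middle representations}
Let $\phi,\psi$ be middle. By Proposition \ref{p:P}, $\Hom(A_\psi,\sP_\phi)=(\kk[x]\otimes\psi\otimes\sgn\otimes\phi)^W$, with the constants in height $-1$. The same formula shows that $\Hom(A_1,\sP_\phi)$ has heights $\leq-2$. Koszul resolutions show that $\Hom(A_\psi,A_1)$ has heights $\leq0$, and that $\End(A_1)$ has heights $\leq-1$ apart from the identity. The analogue of \eqref{eq:bar} for $\cC/\cI$ now shows that $\Hom_o(A_\psi,\sP_\phi)$ has heights $\leq-1$. Cuspidal sheaves give zero. Hence $\sP_\phi\preceq1$. By Proposition \ref{p:dual}, $\sP_\phi^\vee\otimes\sL$ is again a middle summand of $\sP$. So $\sP_\phi^\vee\preceq-1$.

\subsubsection{Cuspidal sheaves}
Let $A$ be cuspidal. Theorem \ref{t:lus}(a) gives $A\preceq2$ and $A^\dagger\preceq2$. Thus $A^\vee=A^\dagger\otimes\sL^{-1}[-2]\preceq-2$, and $A\otimes A^\vee\preceq0$.

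\subsubsection{The handle}
It remains to prove $\sH_0\preceq0$ and $\sH_0^\vee\preceq0$. Let $D$ be the quotient of $\kk[x,y]$ by the $W$-stable complement of $\Delta$ in the space of quadrics. Call an $\cS$-module \emph{basic} if it is $D$, or a middle representation other than $\fh$ placed in height $-1$. In a basic module, the part of type $\phi$ has height $-\ell(\phi)$.

We claim that $\Ext_\cS$ between basic modules has height $0$, the cohomological degree being counted in the height. For two simple modules this is clear from the Koszul resolution. Since $\cS$ is Calabi--Yau, exchanging the two modules negates heights. So it is enough to treat the case where the first module is $D$. The algebra $D$ is Gorenstein with Hilbert function $1,4,1$. Its minimal resolution has $1,9,16,9,1$ generators, in degrees $0,2,3,4,6$. After the homological shift these have heights $0,-1,-1,-1,-2$. The first generator has type $1$ and the last has type $\sgn$. This settles the claim when the second module is simple.

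By self-duality, it remains to exclude positive heights from $\Ext_\cS(D,D)$. They can only come from generators of trivial type in the three inner terms. The element $-1\in W$ acts by $-1$ on the second of these terms, and the third is dual to the first up to $\sgn$. So the only such generators are the three invariant quadrics. A cocycle of positive height would send one of them to $1\in D$ and kill the other six quadrics. Those six are the monomials in the two coordinates belonging to either one of the two eigenvalues of a generating rotation. They generate all cubics, so no such cocycle exists. This proves the claim.

Now let $A$ occur in \eqref{eq:adj}, and consider the bimodule $\Hom_o(A,\sP\otimes\sP^\vee)$. By the cases already treated, its $(\phi,\psi)$-part has heights $\leq\ell(\phi)-\ell(\psi)-2$. Filter it by the distance below this bound. On the graded pieces, the only surviving actions of $x$ and $y$ are those along the chain $1,\fh,\sgn$, and these satisfy the isomorphisms of Lemma \ref{l:T}. So the graded pieces are sums of bimodules $E^*\otimes E'$, with $E,E'$ basic, shifted by heights $\leq-2$. By the claim, the Hochschild homology and cohomology of the bimodule have heights $\leq-2$. By \S\ref{s:handle}, so do $\Hom_o(A,\sH_0)$ and $\Hom_o(A,\sH_0^\vee)$. This proves (a). \qed

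\subsection{Proof of (b)}
For $K$ of finite length, local duality over $\kk[x,y]$ gives $\Hom(K,\one)\simeq\Hom(\one,K)^*$, up to a shift of height $0$. Let $K_i$ be the product of the cones of the $i$th powers of $f_x/\Delta$, $f_y/\Delta$ and the basic invariants. It has finite length and is supported at $o$. On $Y_o$ it is an extension of copies of $\one$ shifted by heights $\leq0$. So $\Hom(\one,K_i\otimes N^\vee)$ has heights $\leq-\ell$, by (a). Therefore $H_o^*(N)=\varinjlim\Hom(K_i\otimes N^\vee,\one)$ has heights $\geq\ell$. \qed

\subsection{Proof of (c) and (d)}
The variety $Y^\circ$ is the quotient by $W$ of the blow-up of $(\fh\oplus\fh)\setminus0$ along the $m$ planes $\fh^s\oplus\fh^s$. The function $\Delta$ vanishes to order one along each exceptional divisor. The group $\GL_2$ acts on the pair $(x,y)$, simply transitively on $\{\Delta\neq0\}$.

On this open set, the pull-backs of $\cP_\phi$ and $\Omega^1$ have invariant frames of height $0$. Let $F$ be the span of such a frame. For each reflection $s$ there is a grading $F=\bigoplus_iF^{s,i}$ such that, at the general point of the divisor of $s$, the bundle is spanned by the $\Delta^iF^{s,i}$:
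\begin{itemize}
\item For $\cP_\phi$ we have $F=\phi$, with $i=0$ on the invariants of $s$ and $i=1$ on the anti-invariants.
\item For $\Omega^1$ we have $F=\End(\fh)$, spanned by the entries $\omega_{ab}$ of $d\gamma\,\gamma^{-1}$, where $\gamma$ is the matrix $(x\,|\,y)$. Choose a basis in which $s=\mathrm{diag}(1,-1)$. Since $\Delta^2$ is a local coordinate on $Y^\circ$, a local frame is $\omega_{11},\ \Delta\omega_{12},\ \Delta^{-1}\omega_{21},\ \Delta^2\omega_{22}$.
\end{itemize}
For a subspace $F'\subseteq F$, let $\deg_sF'$ be the largest weight of a non-zero Pl\"ucker coordinate. This is the degree of the induced filtration. Let $\mu(F')$ be the average over $s$ of $\deg_sF'/\dim F'$. We have $\mu(F)=\ell(\phi)/2$ in the first case and $\mu(F)=1/2$ in the second.

Both filtered spaces are semistable, in the sense that $\mu(F')\geq\mu(F)$ for all $F'\neq0$. By uniqueness of the Harder--Narasimhan filtration, it is enough to test $W$-stable subspaces. This settles the first case. In the second, such a subspace is spanned by some of $\omega_{11}\pm\omega_{22}$ and $\omega_{12}\pm\omega_{21}$. So $\deg_sF'\geq\frac12\dim F'$, unless $F'=\langle\omega_{12},\omega_{21}\rangle$. That happens only for $m=4$, and then the degrees for the two classes of reflections are $0$ and $3$, giving $\mu(F')=3/4$.

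In characteristic zero, semistability of filtered spaces is preserved by tensor products, duals and exterior powers \cite{FW,Tot}. By Proposition \ref{p:free}, $\cH(N)$ is therefore a sum of shifts $\cV[j]$, where $\cV$ has a semistable frame $F$ and $j-2\mu(F)=\ell$.

A non-zero homogeneous section of $\cV$ on $Y_o\setminus o$ is an element $\sigma\in F\otimes\kk[x,y][\Delta^{-1}]$, of degree $b$ say. Let $F'$ be the span of its values. The wedge product of $\dim F'$ suitable $\GL_2$-translates of $\sigma$ is a non-zero function $f$ of degree $b\dim F'$. It has order at least $\deg_sF'$ along the divisor of $s$. Write $f=\Delta^kf_0$, with $f_0$ a polynomial prime to $\Delta$. Restricting to a general plane $y=\lambda x$ shows that $\deg f_0$ is at least the sum of the orders of $f_0$. Hence $\deg f$ is at least twice the average order of $f$. So $b\geq2\mu(F')\geq2\mu(F)$, which proves (c).

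For (d), the fibres of $\pi$ have dimension at most two, so $H^3(Y',\cH(N))=H^4_o(\cH(N))$. The square of the symplectic form trivialises the canonical sheaf of $Y$ and has height $-4$. Now apply local duality on $Y_o$, and (c) for $N^\vee$. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:proof}
Fix representations $\phi_1,\dots,\phi_n$ of $W$, and put
\[
N:=\sH^{\otimes g}\otimes\sP_{\phi_1}\otimes\dots\otimes\sP_{\phi_n}\otimes\sL^{-1},\qquad E:=\Hom(\one,N),\qquad\cV:=\cH(N).
\]
We have to compute $\ch E^\fin$. We write $\chi$ for the alternating sum of the characters of sheaf cohomology, and $f^0,f^\infty$ for the two expansions of a rational function. Below, \emph{summing} means summing over the $\phi_i$ with weights $\prod\dim(\phi_i)\,u^{\ell(\phi_i)}$. For $m\leq3$ we set $u=1$.

\subsection{Away from the origin}\label{s:away}
On $\mathfrak c\setminus0$, the module $E$ is an extension of $\pi_*\cV$ by $R^1\pi_*\cV[-1]$. By \eqref{eq:mel} and Proposition \ref{p:fin}, these two sheaves are the restrictions of Cohen--Macaulay modules of dimensions four and two. The Leray spectral sequence identifies those modules with $H^0(Y^\circ,\cV)$ and $H^1(Y^\circ,\cV)$. Proposition \ref{p:fin} then says that $E$ surjects onto the first, that the kernel surjects onto the second, and that what remains is $E^\fin$.

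Since $Y'\setminus Y^\circ$ has codimension at least two, restriction from $Y'$ to $Y^\circ$ is bijective on $H^0$ and injective on $H^1$. We conclude:
\begin{equation}\label{eq:lift}
\parbox{0.85\textwidth}{For $i=0,1$ we have $H^i(Y',\cV)=H^i(Y^\circ,\cV)$. Every class in these groups comes from $E$, and $E^\fin$ consists of the elements vanishing in both.}
\end{equation}
Put $\beta:=\ch H^0(Y^\circ,\cV)-\ch H^1(Y^\circ,\cV)$.

\subsubsection{Sections}
The module $H^0(Y^\circ,\cV)$ is reflexive, so it can be computed where $W$ acts freely. There $\cV$ comes from a trivial bundle on $\fh\oplus\fh$. By Proposition \ref{p:free}, an element $\gamma$ has trace $\det(z+w\gamma)^2$ on the generators contributed by a handle. Comparing with \eqref{eq:free} shows that the shift in \eqref{eq:mel} multiplies characters by $z^a$. Hence $N$ contributes
\begin{equation}\label{eq:contribution}
(zw)^{-2}\ch E^\fin
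\end{equation}
to $\HH_X$. We have $\sum_\phi\dim(\phi)u^{\ell(\phi)}\phi(\gamma)=p_\gamma$. So, by Molien's formula, $(zw)^{-4}\ch H^0$ sums to the last expression in \eqref{eq:F}, without its minus sign.

\subsubsection{First cohomology}
Near the plane of a reflection $s$, the variety $Y^\circ$ is the quotient of the product of that plane with $T^*\PP^1$ by $C_W(s)/\langle s\rangle$. The bundle $\cV$ is a sum of exterior products. On $T^*\PP^1$, the character of $H^1$ is the Molien series of $H^0$ minus the Euler characteristic, and the latter is a sum over two fixed points. This difference is the function $R$ of \S\ref{s:formula}, and the plane contributes $t_\pm$.

For $m=4,6$ there are two classes of reflections, and $C_W(s)/\langle s\rangle$ is generated by $-s$. So $(zw)^{-4}\ch H^1$ sums to $t_+R(p_1,p_s)+t_-R(p_s,p_{-1})$. For $m=3$ it sums to $t_+R(6,0)$.

\subsection{Localisation}
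The localisation formula on $\PP^2\times\mathfrak c$ gives an identity of rational functions
\[
\chi(Y,\cV)=\chi_x+\chi_o+\chi_y,
\]
where the terms are the characters of the sections of $\cV$ on $Y_x,Y_o,Y_y$. By \S\ref{s:charts} and Proposition \ref{p:free}, the fibre of $\cH(\sH)$ at $p_x$ has character $(z^3+w)^2(z^{2m-1}+w)^2$. So $(zw)^{-4}(\chi_x+\chi_y)$ sums to $M_m(u)$. Note also that $\chi(Y,\cV)-\beta$ is a Laurent polynomial.

\subsubsection{The cases $m=2,3$}
Here $Y'=Y$. By \eqref{eq:ss} and \eqref{eq:lift}, $E^\fin=H^2(Y,\cV)[-2]$. So \eqref{eq:contribution} equals $(zw)^{-4}(\chi(Y,\cV)-\beta)$. For $m=2$, the K\"unneth formula shows that the sum is $R(2,0)^2=\HH_2$. For $m=3$, the point $o$ is the square of the maximal ideal. Its cotangent space has character $z^{-2}+w^{-2}+w^2z^{-4}+z^2w^{-4}$. The bundle $\cH(\sP)$ is the dual of the Procesi bundle, and its fibre at $o$ has character $1+2z^2+2w^2+z^2w^2$ \cite{Hai}. The sum is therefore $\HH_3$.

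\subsection{Truncation}
Let $m=4$ or $6$, and put $k:=\sum\ell(\phi_i)$. Then $N$ has level $\ell=4g+k-2$. Put $f:=\chi_x+\chi_y-\beta$. We have shown that $(zw)^{-4}f$ sums to \eqref{eq:F}.

\subsubsection{Heights below $\ell$}
By Proposition \ref{p:bounds}(b), the map $E\to H^*(Y',N)$ is bijective in these heights. The spectral sequence \eqref{eq:ss} for $Y'$ degenerates, by \eqref{eq:lift}. By Proposition \ref{p:bounds}(d), $H^3$ contributes neither to this range nor to the corresponding range of $\chi(Y',\cV)$. So here $E^\fin=H^2(Y',\cV)[-2]$, with character $(zw)^{-2}(\chi(Y',\cV)-\beta^\infty)$.

The Euler characteristic of the local cohomology of a graded module is the opposite expansion of its Hilbert series. Thus $\chi(Y',\cV)=\chi(Y,\cV)^\infty-\chi_o^0$. As $\chi(Y,\cV)-\beta$ is a Laurent polynomial, we obtain
\[
\ch E^\fin=(zw)^{-2}f^0\qquad\text{in heights less than }\ell .
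\]

\subsubsection{Heights above $\ell$}
Let $\Sigma\subset Y'$ be the divisor of the section $\Delta$ of $\cO(1)$. By Proposition \ref{p:bounds}(a), the map $H^*_\Sigma(N)\to E$ is bijective in these heights. Since $\Sigma\subset Y_x\cup Y_y$, the groups $H_\Sigma^i(\cV)$ vanish unless $i=1,2$. In this range $H^0(Y',\cV)=0$, and $H^1_\Sigma(\cV)\to H^1(Y',\cV)$ is injective, both by Proposition \ref{p:bounds}(c). The latter map is also surjective, by \eqref{eq:lift}. So here $E^\fin=H_\Sigma^2(\cV)[-2]$. The Euler characteristic with support in $\Sigma$ is $(\chi(Y,\cV)-\chi_o)^\infty$. Hence
\[
\ch E^\fin=(zw)^{-2}f^\infty\qquad\text{in heights greater than }\ell .
\]

Height $\ell$ in $E^\fin$ corresponds to total degree $2\ell-4=8g+2k-8$ in \eqref{eq:contribution}. We have proved conditions (1) and (2) of \S\ref{s:formula}.

\subsection{The remaining degree}\label{s:count}
At $(z,w)=(\sqrt q,-1/\sqrt q)$, characters are additive in triangles and are computed by traces of Frobenius. By \eqref{eq:lift}, at this point \eqref{eq:contribution} equals $\ch E-\beta$.

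Let $N_0\in\Ch$ be the product of the cones of the two basic invariants in $y$. It is an extension of the $A_\phi$, and acts on the Grothendieck group of $\Ch$ by $(1-q^2)(1-q^m)$. The trace functions of the $A_\phi$ span the unipotent Deligne--Lusztig characters \cite{Lus90}, and every unipotent character occurs in one of these. So the trace function of the Verdier dual of $N_0$ is $(1-q^2)(1-q^m)$ times the central idempotent of the unipotent characters.

Now $\Hom(\one,N\otimes N_0)=\Hom(\delta,N\otimes\sL\otimes N_0)[2]$ is dual to the compactly supported equivariant cohomology of a stalk at the identity. The Frobenius formula therefore gives
\[
\ch E=\sum_{\rho\ \text{unipotent}}c_\rho^{2g-2}\prod_{i=1}^n\lambda_\rho(\sP_{\phi_i}).
\]
Here $\lambda_\rho(\sP_\phi)$ is the scalar by which the trace function of the corresponding summand of $\Spr$ acts on $\rho$. We have $\lambda_\rho(\one)=1$ and $\lambda_\rho(\sP)=q\,d_\rho c_\rho/(q-1)^2$. The summand $\sL$ is the constant sheaf on the unipotent variety. By Alvis--Curtis duality, $\lambda_\rho(\sL)$ is the degree of the dual of $\rho$ divided by the degree of $\rho$. This is $1$ for every $\rho$ in the table of \S\ref{s:formula}.

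The trivial and Steinberg characters contribute $\chi_x$ and $\chi_y$. In the Grothendieck group,
\[
\sum_\phi\dim(\phi)u^{\ell(\phi)}\sP_\phi=u\sP+(1-u)\one+(u^2-u)\sL .
\]
So the contributions of the other characters sum to \eqref{eq:Z}. This is condition (3). Thus, for every $m$, the contributions \eqref{eq:contribution} sum to $\HH_m$ at $u=1$.

\subsection{Conclusion of the proof}
Let $W$ again denote the Weyl group of $G$. By \eqref{eq:mel} and Proposition \ref{p:fin},
\[
\HH_X=\sum_\kappa[W:W_\kappa]^{n-1}\,\HH_{|W_\kappa|/2},
\]
where $\kappa$ runs over the isolated points of the dual torus. In type $A$ these are the central points, four for $\PGL_2\times\PGL_2$ and three for $\PGL_3$. For $\SO_5$ there are two central points, and two points with $m=2$. For $G_2$ there is the identity, two points with $m=3$, and three points with $m=2$. This gives the four formulas of Theorem \ref{t:main}. \qed

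\section{Examples}\label{s:examples}
Put $h_k:=z^{2k}+z^{2k-2}w^2+\dots+w^{2k}$.

\subsection{The case $(g,n)=(0,3)$}
We find $\HH_2=1$, $\HH_3=h_1+6$ and
\[
\HH_4=h_2+6h_1+19,\qquad\HH_6=h_4+6h_3+19h_2+44h_1+85.
\]
This gives the following table.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|}\hline
G&\HH_X&\text{Poincar\'e polynomial}\\ \hline
\SO_5&2h_2+12h_1+46&2+14t^2+60t^4\\ \hline
G_2&h_4+6h_3+19h_2+52h_1+160&1+7t^2+26t^4+78t^6+238t^8\\ \hline
\end{array}
\]
The Euler characteristics are $76$ and $350$, as in \cite[\S7]{GKNW}.

\subsection{The case $(G,g,n)=(\SO_5,1,1)$}
Here $\HH_2=(h_1+1)^2$, and
\begin{align*}
\HH_{4,0}&=3,\\
\HH_{4,1}&=2h_3+2h_2+(8+4zw)h_1+4zw,\\
\HH_{4,2}&=h_4+(1+2zw)h_2+4z^2w^2.
\end{align*}
Therefore
\[
\tfrac12\HH_X=h_4+2h_3+(4+2zw)h_2+(10+4zw)h_1+5z^2w^2+4zw+4 .
\]
Specialising recovers the counting polynomial
\[
f_X=2q^8+4q^7+6q^6+16q^5+16q^4+16q^3+6q^2+4q+2
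\]
of \cite[\S7]{GKNW}. The terms with odd exponents are the odd cohomology of $X$, which cancels in the count.

\end{document}
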